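\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ts}{\widetilde{\mathfrak{s}}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\dlog}{\,d\log}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
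\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Lower central series of the non-Fano arrangement]
{Odd zeta values and the lower central series of the non-Fano arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the ranks of all the lower central series quotients of the
fundamental group of the complement of the non-Fano arrangement, a case left
unsolved by Suciu and Roos. The answer involves the series
$1/(1-t^3-t^5-t^7-\cdots)$, familiar from the theory of multiple zeta values.
The proof combines the monodromy of a Knizhnik--Zamolodchikov connection
with a computation in characteristic $2$.
\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be the fundamental group of the complement of an arrangement of lines
in the complex projective plane, and let $\phi_k$ be the rank of the $k$th
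quotient of its lower central series. By a theorem of Kohno \cite{kohno1},
the $\phi_k$ are the dimensions of the graded pieces of the holonomy Lie
algebra, which has an explicit quadratic presentation. No general formula
for them is known. There are formulae for fibre-type arrangements
\cite{kohno2,falkrandell}, decomposable arrangements \cite{papadimasuciu} and
graphic arrangements \cite{limaschenck}, and Roos \cite{roos} found eight
lines for which the associated Hilbert series is transcendental.

The non-Fano arrangement consists of seven lines, with six triple points and
three double points. It is obtained by adding one line to the reflection
arrangement of type $D_3$. Suciu \cite{suciu} computed its first seven ranks.
Roos obtained $\phi_8=3148$ and $\phi_9=9857$ by machine, and recorded the
determination of the whole sequence as an unsolved case
\cite[end of Section 3]{roos}. As far as we know, nothing further has been
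proved.

Our purpose is to solve this problem (Theorem \ref{mainthm}). The formula
contains the Hilbert series of the free associative algebra on generators
of degrees $3,5,7,\dots$, and for a reason: the odd zeta values give
derivations which produce infinitely many independent syzygies among the
defining relations of the holonomy Lie algebra. The harder point is that
there are no other syzygies.

Several of the ideas come from the study of multiple zeta values. We obtain
our derivations from complex conjugation, as in the theory of single-valued
periods \cite{brownsv}. We prove their independence by Deligne's method
\cite{deligne} of passing to the lowest depth and then reducing modulo $2$.
A closely related curve of configurations, and a $2$-adic upper bound of the
same size as that in Proposition \ref{upperprop}, occur in the work of Hirose
and Sato \cite{hirosesato}. We also recall, without having been able to check
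it, that rewriting Lie polynomials modulo $2$ in terms of squares of the
generators has been used in recent work on the Deligne--Drinfeld conjecture,
and we claim no priority for that device. None of the theorems of these
works is needed below.

In Section 1 we reduce the problem to one about a subalgebra of a free Lie
algebra on two generators. The results are stated in Section 2. Section 3
constructs the derivations, and Section 4 contains the argument in
characteristic $2$ and the proof of the formula. In Section 5 we compute the
homology of the holonomy Lie algebra, and refine the formula to take account
of the symmetry group $S_4$.

\section{Some Lie algebras attached to the arrangement}
Lie algebras are positively graded, and are over $\Q$ unless otherwise stated.
A subscript $\Z$ or $\C$ indicates the same presentation over that ring.
We write $L(\cdots)$ for a free Lie algebra, and put
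\[ f_\fg(t):=\prod_{k\geq1}(1-t^k)^{\dim\fg_k}. \]
By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $1/f_\fg$ is the Hilbert
series of the enveloping algebra $U(\fg)$. If $\fg$ is free on a graded space
with Hilbert series $V(t)$, then $f_\fg=1-V(t)$. We use two standard facts from
\cite{reutenauer}. Over a field, subalgebras of free Lie algebras are free.
Over any commutative ring, the ideal of $L(g_0,\dots,g_m)$ generated by
$g_1,\dots,g_m$ is freely generated by the elements $\ad(g_0)^ig_j$ with
$i\geq0$, $j\geq1$ (Lazard elimination).

Taking one of the seven lines as the line at infinity, we can write the
complement of the non-Fano arrangement as
\[ M=\{(p,q)\in\C^2\,|\,(p^2-1)(q^2-1)(p^2-q^2)\neq0\}. \]
Its \textbf{holonomy Lie algebra} $\fh$ has generators $X,Y,x,y,z,c$ of degree
$1$ and nine quadratic relations. These say that $[z,c]=0$, and that the sum
of each of the triples
\[ \{X,x,z\},\quad\{Y,y,z\},\quad\{X,y,c\},\quad\{Y,x,c\} \]
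commutes with the members of that triple. They express the flatness of
$d-\omega$, where
\begin{align*}
\omega={}&X\dlog(p-1)+Y\dlog(p+1)+x\dlog(q-1)+y\dlog(q+1)\\
&+z\dlog(p-q)+c\dlog(p+q).
\end{align*}
The theorem of Chen and Kohno \cite{chen,kohno1} states that parallel transport
induces an isomorphism
\begin{equation}\label{kohnoeqn}
\rho_M:\C[\pi_1(M)]^\wedge\longrightarrow U(\fh_\C)^\wedge,
\end{equation}
where both algebras are completed at their augmentation ideals. In particular,
$\phi_k=\dim\fh_k$.

Let $\fn$ be the ideal of $\fh$ generated by $c$, and let $\fp:=\fh/\fn$.
The six remaining relations can be written as
\begin{equation}\label{actioneqn}
\begin{aligned}
{}[X,x]&=[x,z],&[X,y]&=0,&[X,z]&=[z,x],\\
[Y,x]&=0,&[Y,y]&=[y,z],&[Y,z]&=[z,y].
\end{aligned}
\end{equation}
So $\fp$ is the semidirect product of $L(X,Y)$ and the ideal $F:=L(x,y,z)$,
and the same holds over $\Z$. Thus $f_\fp=(1-2t)(1-3t)$, and $\fp$ has
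homological dimension $2$. Put $z':=-(X+Y+x+y+z)\in\fp$. It follows from
\eqref{actioneqn} that $[z,z']=0$, and that the sum of each of the triples
$\{X,Y,z'\}$ and $\{x,y,z'\}$ commutes with its members. Hence $\fp$ has an
involution $\tau$ which fixes $X$ and $y$, exchanges $Y$ with $x$, and
exchanges $z$ with $z'$.

The elements $X+y$, $Y+x$, $z$ of $\fh$ commute with $c$. Let $\ts$ be the
subalgebra they generate, and let $\fs$ be its image in $\fp$.
To study $\fs$, put $\ff:=L(u,v)$ and $K:=u+v$, and define homomorphisms
$\alpha,\delta:\ff\to\fp$ by
\[ \alpha u=X+y,\quad\alpha v=Y+x,\qquad\delta u=X+x,\quad\delta v=Y+y. \]
Both are sections of the projection $\fp\to\fp/F\cong\ff$, and $\delta(\ff)$
commutes with $z$. We have $\fs=\alpha(\ff)\ltimes\fs_0$, where
$\fs_0=\fs\cap F$ is the ideal of $\fs$ generated by $z$. Since $\tau$ fixes
$\alpha(\ff)$ pointwise and $z'\in\fs$, it preserves $\fs$.

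\begin{definition}
Let $\fk:=\{h\in\ff\,|\,\delta h\in\fs\}$ and
$\fj:=\{h\in\ff\,|\,[K,h]\in\fk\}$.
\end{definition}
\noindent
The subalgebra $\fk$ contains $K$, because $\delta K=\alpha K$. Therefore
$\fk\subseteq\fj$.

\begin{proposition}\label{coverprop}
For $\theta\in U(\ff)$, the element $\ad(\alpha\theta)z$ lies in
$[\fs_0,\fs_0]$ if and only if $\theta\in U(\ff)\fk$. Consequently
\[ f_\fs=1-2t-tf_\fk. \]
\end{proposition}
\begin{proof}
Let $T:=U(F)$, with augmentation ideal $T_+$, and let $J:=\fs_0T$. By PBW,
$T$ is a free left $U(\fs_0)$-module on a homogeneous basis containing $1$, so
$\fs_0\cap JT_+=[\fs_0,\fs_0]$. Since $T$ is the free algebra on $x,y,z$ and
$J$ is a right ideal, $JT_+=Jx\oplus Jy\oplus Jz$.

Write $\sum\theta'\otimes\theta''$ for the coproduct and $S$ for the antipode,
and put $\ell(\theta):=\sum\alpha(\theta')\delta(S\theta'')$. This lies in $T$,
by induction on degree, because for $h\in\{u,v\}$ we have
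\[ \ell(h\theta)=[\delta h,\ell(\theta)]+(\alpha h-\delta h)\ell(\theta). \]
As $z$ commutes with $\delta(\ff)$,
\[ \ell(\theta)z=\sum\alpha(\theta')\,z\,\delta(S\theta'')
=\sum(\ad(\alpha\theta')z)\,\ell(\theta'')
\equiv\ad(\alpha\theta)z\pmod{JT_+}. \]
So $\ad(\alpha\theta)z\in[\fs_0,\fs_0]$ if and only if $\ell(\theta)\in J$.

Now $\fs U(\fp)=\alpha(\ff)U(\fp)\oplus J$, whence $J=T\cap\fs U(\fp)$, and
$\ell(\theta)\equiv\delta(S\theta)$ modulo $\fs U(\fp)$. The condition is
therefore equivalent to $\delta\theta\in U(\fp)\fs$. By PBW this means
$\theta\in U(\ff)\fk$.

The elements $\ad(\alpha\theta)z$ generate the Lie algebra $\fs_0$, which is
free because it lies in $F$. We have shown that its abelianization has Hilbert
series $tf_\fk/(1-2t)$. The formula follows from $f_\fs=(1-2t)f_{\fs_0}$.
\end{proof}

\begin{proposition}\label{freeprop}
Suppose that the map $\ts\to\fs$ is injective. Then $\fn$ is a free Lie algebra,
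and $\fn/[\fn,\fn]$ is the $\fp$-module $U(\fp)/U(\fp)\fs$, generated by $c$.
Consequently $f_\fh=f_\fp-tf_\fs$.
\end{proposition}
\begin{proof}
Put $U:=U(\fh)$, $\overline U:=U(\fp)$ and $V:=\fh_1$, and let
$R\subset\Lambda^2V$ be the space of relations. The trivial $U$-module has a
free resolution beginning
\[ \cdots\to U\otimes R\xrightarrow{\ \partial\ }U\otimes V\to U,\qquad
\partial(\xi\otimes g\wedge g')=\xi g\otimes g'-\xi g'\otimes g. \]
Applying $\overline U\otimes_U-$ gives a complex which computes $H_*(\fn)$.

Let $g_1,g_2,g_3$ be the three generators of $\ts$, and let $R'\subset R$ be
spanned by the $g_i\wedge c$. The complex
$\overline U\otimes R\to\overline U\otimes V\to\overline U$ has the subcomplex
\[ \overline U\otimes R'\to\overline U\otimes c\to0,\qquad
\xi\otimes g_i\wedge c\mapsto\xi g_i\otimes c. \]
The quotient is the complex attached to the presentation \eqref{actioneqn} of
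$\fp$. It is exact in degrees $1$ and $2$, because $f_\fp=1-5t+6t^2$.
Hence $H_1(\fn)=\overline U/\overline U\fs$, and every $2$-cycle lies in
$\overline U\otimes R'$.

Since $\overline U$ is free over $U(\fs)$, the module of $2$-cycles is generated
by elements $\sum\xi_i\otimes g_i\wedge c$ with $\xi_i\in U(\fs)$ and
$\sum\xi_ig_i=0$. By hypothesis we may regard the $\xi_i$ as elements of
$U(\ts)\subset U$ satisfying the same equation, and they commute with $c$.
By exactness, $\sum\xi_i\otimes g_i=\partial\eta$ for some $\eta\in U\otimes R$.
Then $\sum\xi_i\otimes g_i\wedge c+c\eta$ is a cycle of the resolution, hence
a boundary, and it lifts the given cycle. Thus $H_2(\fn)=0$, and so the graded
Lie algebra $\fn$ is free. Finally
$f_\fh=f_\fp f_\fn=f_\fp(1-tf_\fs/f_\fp)$.
\end{proof}

\section{Statement of the results}
Define
\[ E(t):=\frac{1}{1-t^3-t^5-t^7-\cdots}=\frac{1-t^2}{1-t^2-t^3}
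=1+t^3+t^5+t^6+t^7+2t^8+\cdots. \]
The coefficient of $t^n$ counts the sequences of odd integers $\geq3$ with sum
$n$. By \cite{brownmtm} it is also the dimension of the space of motivic
multiple zeta values of weight $n$ modulo $\zeta(2)$.

\begin{theorem}\label{mainthm}
The ranks $\phi_k$ of the lower central series quotients of $\pi_1(M)$ are
given by
\begin{align*}
\prod_{k\geq1}(1-t^k)^{\phi_k}&=(1-3t)^2-t^3E(t)\\
&=\frac{1-6t+8t^2+4t^3-3t^4-8t^5}{1-t^2-t^3}.
\end{align*}
\end{theorem}
\noindent
The complement of the corresponding seven planes in $\C^3$ is $\C^*\times M$,
so for its group one multiplies by $1-t$, which changes only $\phi_1$.
The first ranks are as follows.
{\small
\[ \begin{array}{c|ccccccccccc}
k&1&2&3&4&5&6&7&8&9&10&11\\\hline
\phi_k&6&6&17&42&123&341&1041&3148&9857&31117&99816
\end{array} \]}%
The values for $k=8,9$ agree with those found by Roos. They depend on all the
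terms $t^3+t^6+t^8+t^9$ of $t^3E(t)$ in this range.
We will deduce Theorem \ref{mainthm} in Section 4 from the following result.

\begin{theorem}\label{subthm}
The map $\ts\to\fs$ is an isomorphism, and
\[ f_\fk=1-tE(t),\qquad f_\fs=1-3t+t^2E(t). \]
\end{theorem}
\noindent
In Section 5 we will see that the term $t^3E(t)$ is accounted for by a single
homology group.

\begin{theorem}\label{homthm}
The Lie algebra $\fh$ has homological dimension $3$, and $H_3(\fh)$ has Hilbert
series $t^3E(t)$.
\end{theorem}
\noindent
In particular $U(\fh)$ is not Koszul, the first failure being in degree $6$.
We can also describe the Yoneda algebra of the Orlik--Solomon algebra
$H^*(M;\Q)$, which was the subject of \cite{roos}.

\begin{corollary}
The algebra $\Ext_{H^*(M;\Q)}(\Q,\Q)$ is not finitely generated, and
\[ \sum_{i,j}\dim\Ext^{i,j}_{H^*(M;\Q)}(\Q,\Q)\,r^it^j
=\frac{1}{(1-3rt)^2-(1+r)r^2t^3E(rt)}. \]
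\end{corollary}
\begin{proof}
The algebra $H^*(M;\Q)$ is a quotient of an exterior algebra, with Hilbert
series $(1+3t)^2$ and quadratic dual $U(\fh)$. Since it vanishes in degree $3$,
L\"ofwall's formula \cite[(2.10)]{roos} gives the reciprocal of the left-hand
side as $(1+r^{-1})f_\fh(rt)-r^{-1}(1-3rt)^2$. By \cite[Theorem 2.1]{roos}, the
Yoneda algebra is finitely generated if and only if $H_3(\fh)$ is
finite-dimensional. Now apply Theorems \ref{mainthm} and \ref{homthm}.
\end{proof}

\section{Tangential derivations}
In this section scalars are extended to $\C$, which changes no dimensions.
Let $\fe:=L(e,a,b)$, and define $\iota:\fe\to\fh$ by
\[ \iota e=X+y,\qquad\iota a=z,\qquad\iota b=-(X+Y+x+y+z). \]
Its image is $\ts$. Its kernel $N$ contains $[a,b]$, since $z$ commutes with
$X+x$ and $Y+y$. The \textbf{depth} of a monomial is its degree in $a$ and $b$
together. Put $a_m:=\ad(e)^ma$ and $b_m:=\ad(e)^mb$.

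A derivation $D$ of $\fe$ is \textbf{tangential}, with data $(\varphi,\psi)$, if
\[ De=0,\qquad Da=[\varphi,a],\qquad Db=[\psi,b]. \]
If $D'$ has data $(\varphi',\psi')$, then $[D,D']$ is tangential with data
\begin{equation}\label{bracketeqn}
(D\varphi'-D'\varphi-[\varphi,\varphi'],\ D\psi'-D'\psi-[\psi,\psi']).
\end{equation}

\begin{proposition}\label{derprop}
For each odd $n\geq3$ there is a tangential derivation $D_n$ of degree $n$
which preserves $N$, commutes with the exchange of $a$ and $b$, and has data
\[ \varphi_n\equiv(2^{n-1}-1)b_{n-1}-2^{n-1}a_{n-1},\qquad
\psi_n\equiv(2^{n-1}-1)a_{n-1}-2^{n-1}b_{n-1} \]
modulo terms of depth $\geq2$.
\end{proposition}
\begin{proof}
Let $\Sigma:=\C\setminus\{0,\pm1\}$, with coordinate $s$, and let
\[ \omega_\Sigma:=e\dlog s+a\dlog(s-1)+b\dlog(s+1). \]
Parallel transport gives an isomorphism
$\rho:\C[\pi_1(\Sigma)]^\wedge\to U(\fe)^\wedge$. Let $I$ be the kernel of
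$\iota:U(\fe)^\wedge\to U(\fh)^\wedge$. We first show that $\rho^{-1}(I)$ is
stable under complex conjugation of coefficients.

Put $p(s):=(1-s)/(1+s)$, and choose a bouquet of three loops in $\Sigma$ onto
which $\Sigma$ deformation retracts. For small $\epsilon>0$, the map
$s\mapsto(p(s),\epsilon-p(s))$ sends this bouquet into $M$, and pulls $\omega$
back to $\iota(\omega_\Sigma)+O(\epsilon)$. So the transport around the image
of a loop $\sigma$ is $\rho_\epsilon(\sigma)=\iota\rho(\sigma)+O(\epsilon)$ in
each degree. Fix a small $\epsilon_0$, let $j:\pi_1(\Sigma)\to\pi_1(M)$ be the
homomorphism induced at $\epsilon=\epsilon_0$, and let $g(\epsilon)$ be the
transport along the path traced by the base point. Then
\[ \rho_\epsilon(\sigma)=g(\epsilon)\,\rho_M(j\sigma)\,g(\epsilon)^{-1}. \]
On that path $\omega$ is $c\,d\epsilon/\epsilon$ plus a form regular at
$\epsilon=0$, so $\epsilon^{-c}g(\epsilon)$ has an invertible limit $g_0$ as
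$\epsilon\to0$. Since $c$ commutes with the image of $\iota$, we also have
$\epsilon^{-c}\rho_\epsilon(\sigma)\epsilon^c\to\iota\rho(\sigma)$. Hence
$\iota\rho=g_0(\rho_Mj)g_0^{-1}$. By \eqref{kohnoeqn}, $\rho^{-1}(I)$ is the
kernel of the map induced by $j$ on completed group algebras, and this is
stable under conjugation.

Moving the base point conjugates $\rho$ by a unit, which does not affect
$\rho^{-1}(I)$. We may therefore use the standard tangential base point at $0$.
Then $\pi_1(\Sigma)$ has free generators $\sigma_0,\sigma_+,\sigma_-$ with
\begin{gather*}
\rho(\sigma_0)=\exp(2\pi ie),\qquad
\rho(\sigma_+)=\Phi_+^{-1}\exp(2\pi ia)\Phi_+,\\
\rho(\sigma_-)=\exp(-\pi ie)\,\Phi_-^{-1}\exp(2\pi ib)\Phi_-\exp(\pi ie);
\end{gather*}
see \cite{drinfeld,enriquez}. Here $\Phi_\pm$ is the regularized transport
along the real segment from $0$ to $\pm1$. It is group-like with real
coefficients, and exchanging $a$ and $b$ exchanges $\Phi_+$ and $\Phi_-$.
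Modulo depth $2$, the horizontal section normalized at $0$ is
\[ \Bigl(1-\sum_{n\geq1}\bigl(\Li_n(s)a_{n-1}+\Li_n(-s)b_{n-1}\bigr)\Bigr)s^e, \]
as one checks by differentiating. So for $n\geq2$ the part of $\Phi_+$ of degree
$n$ and depth $1$ is
\begin{equation}\label{deptheqn}
-\zeta(n)\bigl(a_{n-1}-(1-2^{1-n})b_{n-1}\bigr).
\end{equation}

Let $\bar\rho$ be the $\C$-linear isomorphism whose values on loops are the
complex conjugates of those of $\rho$. Let $\nu$ be the automorphism which is
$(-1)^n$ in degree $n$. The ideal $I$ is graded and defined over $\Q$, so by
the above it is preserved by $\Theta:=\nu\bar\rho\rho^{-1}$. The formulae for
$\rho$ show that $\Theta=\nu\Psi\nu\Psi^{-1}$, where $\Psi$ is the automorphism
\[ e\mapsto e,\qquad a\mapsto\Phi_+^{-1}a\Phi_+,\qquad
b\mapsto\Phi_-^{-1}b\Phi_-. \]
Thus $\log\Theta$ is a tangential derivation of the completion of $\fe$. It
preserves $I$ and commutes with the exchange of $a$ and $b$, and so do its
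homogeneous components. The data of $\log\Psi$ have depth $\geq1$, so by the
Campbell--Hausdorff formula $\log\Theta$ and $\nu(\log\Psi)\nu-\log\Psi$ have
the same data modulo depth $2$. For odd $n\geq3$, the first datum of the
degree-$n$ component of $\log\Theta$ is therefore twice \eqref{deptheqn},
modulo depth $2$. Take $D_n$ to be $2^{n-2}/\zeta(n)$ times this component.
\end{proof}

Let $\overline D_n$ be the part of $D_n$ which raises depth by exactly $1$. It
has integer coefficients, and its reduction modulo $2$ is
\begin{equation}\label{modtwoeqn}
e\mapsto0,\qquad a\mapsto[b_{n-1},a],\qquad b\mapsto[a_{n-1},b].
\end{equation}
For each sequence $\bn=(n_1,\dots,n_r)$ of odd integers $\geq3$, with $r\geq0$,
put
\[ r_\bn:=D_{n_1}\cdots D_{n_r}[a,b]\in N. \]

\begin{proposition}\label{relprop}
The Hilbert series of the quotient of $U(\fe)$ by the ideal generated by the
$r_\bn$ is at most $1/(1-3t+t^2E(t))$, coefficient by coefficient. Hence the
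same bound holds for $U(\ts)$ and $U(\fs)$.
\end{proposition}
\begin{proof}
The part of $r_\bn$ of depth $r+2$ is
$\bar r_\bn:=\overline D_{n_1}\cdots\overline D_{n_r}[a,b]$, and there are no
terms of lower depth. The dimensions of the quotient can only increase if we
replace $r_\bn$ by $\bar r_\bn$, and then reduce modulo $2$.

Order the words of each length by declaring words with fewer letters $a$ to be
larger, and breaking ties lexicographically with $a>e>b$. This order is
compatible with multiplication. By \eqref{modtwoeqn}, every term of
$\bar r_\bn$ modulo $2$ contains $a$, and the terms containing it once add up to
$[\ad(b_{n_r-1})\cdots\ad(b_{n_1-1})a,\,b]$. The largest word is therefore
\[ a\,(e^{n_1-1}b)\cdots(e^{n_r-1}b)\,b. \]
Such a word has $a$ as its first letter and nowhere else, and it ends at the
first $b$ not preceded by $e$. So no two occurrences of these words can overlap
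or contain one another. Their generating function by length is $t^2E(t)$.
It follows (see \cite{anick}) that the words containing none of them have
generating function $1/(1-3t+t^2E(t))$, and these words span the quotient.
\end{proof}

The same derivations give elements of $\fj$. Let $\ff^+$ be the ideal of $\ff$
generated by $K$. It contains all elements of degree $\geq2$, and it is freely
generated by the $K_m:=\ad(u)^mK$. Let $\fI$ be the ideal \emph{of $\ff^+$}
generated by $K$, so that $\ff^+/\fI=L(K_1,K_2,\dots)$. Let $\gamma_n$ be the
dimension in degree $n$ of the free Lie algebra with one generator in each odd
degree $\geq3$. Thus $\prod(1-t^n)^{\gamma_n}=1/E(t)$.

\begin{proposition}\label{lowerprop}
For $n\geq3$, the image of $\fj_n$ in $\ff^+/\fI$ has dimension at least
$\gamma_n$.
\end{proposition}
\begin{proof}
Let $\varphi\mapsto\varphi^\circ$ be the homomorphism $\fe\to\ff$ given by
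$e\mapsto u$, $a\mapsto0$, $b\mapsto-K$. The image of $\varphi$ in $\fs$ is
congruent to $\alpha(\varphi^\circ)$ modulo $\fs_0$. Let $D$ be a tangential
derivation which preserves $N$, with data $(\varphi,\psi)$, and put
$h:=(\psi-\varphi)^\circ$. Then
\[ [a,[\psi-\varphi,b]]=D[a,b]-[\varphi,[a,b]]\in N. \]
Mapping this to $\fs$, we find that $[\alpha[K,h],z]\in[\fs_0,\fs_0]$.
By Proposition \ref{coverprop}, $[K,h]$ lies in $\ff\cap U(\ff)\fk=\fk$. That
is, $h\in\fj$.

Apply this to $D=w(D_3,D_5,\dots)$, where $w$ is a Lie monomial with $r$ letters
and total degree $n$. By \eqref{bracketeqn}, its data have depth $\geq r$, and
their parts $\bar\varphi,\bar\psi$ of depth $r$ are integral. Modulo $2$ and the
ideal generated by $a$, we claim that
\[ \bar\psi\equiv0,\qquad\bar\varphi\equiv w(b_2,b_4,\dots). \]
This holds for $r=1$. If it holds for a monomial, then the corresponding
derivation has its lowest-depth part taking values in that ideal modulo $2$.
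So only the bracket terms of \eqref{bracketeqn} survive, and the claim follows
by induction.

Thus $h$ has degree $\geq r$ in the generators $K_m$, and its part of degree $r$
is integral and congruent to $w(K_2,K_4,\dots)$ modulo $2$. As $w$ runs over the
$\gamma_n$ monomials of a Hall basis, these parts are independent in
$L(K_1,K_2,\dots)$ modulo $2$. Hence they are independent over $\C$, and so are
the elements $h$ modulo $\fI$.
\end{proof}

\section{Proof of the formula}
We now bound $\fk$ from above. Let $F'$ be the kernel of the homomorphism from
$F$ to a one-dimensional Lie algebra given by $x,y\mapsto1$, $z\mapsto0$. Let
$\fz$ be the ideal \emph{of $F'$} generated by $z$.

\begin{lemma}\label{ideallem}
We have $\fs_0\subseteq\fz$. Moreover $\fk_n\subseteq\fI$ for $n\geq2$.
\end{lemma}
\begin{proof}
The subalgebra $F'$ is an ideal of $\fp$. The elements of $\delta(\ff)$ act on
it by derivations which kill $z$, so they preserve $\fz$. The elements
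$\alpha u,\alpha v$ differ from $\delta u,\delta v$ by $\pm(x-y)\in F'$, so they
also preserve $\fz$. This proves the first statement.

Let $h\in\fk_n$ with $n\geq2$. Then $\tau\delta h\in\fs$. We have
$\tau\delta v=x+y$ and $\tau\delta K=-z-z'$, and $z'$ commutes with $x+y$ and
$z$. So $\tau\delta h$ is obtained from $h$ by the substitution $v\mapsto x+y$,
$K\mapsto-z$. It lies in $\fs\cap F=\fs_0$, hence in $\fz$. By Lazard
elimination, $\ff^+$ is free on the $\ad(v)^mK$, and $F'$ is free on the
$\ad(x+y)^mz$ together with the $\ad(x+y)^m(x-y)$. The substitution therefore
induces an injection $\ff^+/\fI\to F'/\fz$, and $h\in\fI$.
\end{proof}

We next work in $U(\fp_\Z)\otimes\F_2$. As a vector space this is
$\F_2\langle x,y,z\rangle\otimes\F_2\langle X,Y\rangle$, and $X,Y$ act on the
first factor by the derivations \eqref{actioneqn}. Recall that
$\ad(\xi)^2=\ad(\xi^2)$ in characteristic $2$. Put
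\[ g:=x+y,\qquad m:=[x,z],\qquad m':=[y,z]=m+[g,z]. \]
Let $T^0$ be the subalgebra generated by $x^2,y^2,g,z,m$, and let $R^0$ be the
subalgebra generated by $X^2,Y^2,X+Y$.

\begin{lemma}\label{squarelem}
The algebras $T^0$ and $R^0$ are free on the stated generators, and $T^0$ is
stable under $\ad(x)$. Likewise, the subalgebra of $\F_2\langle u,v\rangle$
generated by $u^2,v^2,K$ is stable under $\ad(u)$.
\end{lemma}
\begin{proof}
Stability of $T^0$ follows from
\[ [x,y^2]=[g,y^2],\qquad[x,g]=g^2+x^2+y^2,\qquad[x,m]=[x^2,z]. \]
Hence $T^0+T^0x$ is a subalgebra, so it is all of $\F_2\langle x,y,z\rangle$.
If $H$ is the Hilbert series of $T^0$, then coefficientwise
\[ \frac1{1-3t}\leq(1+t)H\leq\frac{1+t}{1-2t-3t^2}=\frac1{1-3t}. \]
So $T^0$ is free. The same argument without $z$ and $m$ proves the rest.
\end{proof}

Let $\mathcal F:=\F_2\langle A,B,C\rangle$ be a free algebra, whose elements we
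regard as operators on $\mathcal F$ by left multiplication. Define derivations
$\partial,\partial'$ of $\mathcal F$ by
\[ \partial A=\partial C=0,\quad\partial B=[C,B],\qquad
\partial'A=\partial'B=[A,B],\quad\partial'C=0. \]
For $\xi\in\mathcal F$ we have $[\partial,\xi]=\partial\xi$ as operators, and
similarly for $\partial'$.

\begin{lemma}\label{replem}
The subspace $T^0R^0$ is a subalgebra, and it has a representation $\pi$ on
$\mathcal F$ given by
\begin{gather*}
X^2\mapsto A,\qquad Y^2\mapsto0,\qquad X+Y\mapsto C+\partial,\\
x^2\mapsto B,\qquad y^2\mapsto0,\qquad g\mapsto\partial,\qquad z\mapsto0,
\qquad m\mapsto\partial'.
\end{gather*}
\end{lemma}
\begin{proof}
By \eqref{actioneqn}, $X$ and $Y$ act on the generators of $T^0$ as follows.
\[ \begin{array}{c|ccccc}
&x^2&y^2&g&z&m\\\hline
X&[x^2,z]&0&m&m&[m+x^2,z]\\
Y&0&[y^2,z]&m'&m'&[y^2,z]+[g,m']
\end{array} \]
Also $[Y,m']=[m'+y^2,z]$. So $X$ and $Y$ preserve $T^0$, and $T^0R^0$ is a
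subalgebra. Modulo the ideal of $T^0$ generated by $z$ we have $m'\equiv m$,
and the table gives the following actions.
\[ \begin{array}{c|ccccc}
&x^2&y^2&g&z&m\\\hline
X+Y&0&0&0&0&[g,m]\\
X^2&[x^2,m]&0&0&0&[x^2,m]\\
Y^2&0&[y^2,m]&0&0&[y^2,m]
\end{array} \]
Since $T^0R^0\cong T^0\otimes R^0$ and both factors are free, the commutators of
these three generators with these five form a complete set of relations. We
must check that $\pi$ respects the second table. For the first row, we have
\[ [C+\partial,B]=0,\qquad[C+\partial,\partial]=0,\qquad
[C+\partial,\partial']=[\partial,\partial']. \]
For the second, we have
\[ [A,B]=[B,\partial'],\qquad[A,\partial]=0,\qquad
[A,\partial']=[B,\partial']. \]
In the third row, and in the columns of $y^2$ and $z$, both sides vanish.
\end{proof}

Let $\lambda_n$ be the dimension in degree $n$ of the free Lie algebra on two
generators of degrees $1$ and $2$. Thus $\prod(1-t^n)^{\lambda_n}=1-t-t^2$.

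\begin{proposition}\label{upperprop}
For $n\geq2$ we have $\dim\fj_n\leq\lambda_n$.
\end{proposition}
\begin{proof}
First let $h\in\fk\cap\ff_\Z$ be homogeneous of degree $\geq2$. Then
$\delta h-\alpha h$ lies in $\fs\cap F=\fs_0$, hence in $\fz$ by Lemma
\ref{ideallem}. The Lie ring $F'\cap F_\Z$ is free on the elements
$\ad(x)^i(x-y)$ and $\ad(x)^iz$. Its quotient by the ideal generated by $z$ is
again free, hence torsion-free. So $\delta h-\alpha h$ belongs to that ideal
over $\Z$. By Lemma \ref{squarelem}, its reduction modulo $2$ lies in the ideal
of $T^0$ generated by $z$, and is therefore killed by $\pi$.

By Lemma \ref{squarelem} and Lazard elimination, we can write
$h\equiv P(u^2,v^2,K)$ modulo $2$ for a noncommutative polynomial $P$. The
relevant elements and their images under $\pi$ are
\begin{align*}
(\alpha u)^2&=X^2+y^2\mapsto A,&(\delta u)^2&=X^2+x^2+m\mapsto A+B+\partial',\\
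(\alpha v)^2&=Y^2+x^2\mapsto B,&(\delta v)^2&=Y^2+y^2+m'\mapsto\partial',
\end{align*}
and $\alpha K=\delta K\mapsto C$. Hence
$P(A,B,C)=P(A+B+\partial',\partial',C)$ as operators. Apply both sides to
$1\in\mathcal F$. The derivation $\partial'$ kills the subalgebra generated by
$A+B$ and $C$, so we obtain
\begin{equation}\label{keyeqn}
P(A,B,C)=P(A+B,0,C)\quad\text{in }\mathcal F.
\end{equation}

Now let $h\in\fj_n\cap\ff_\Z$, and again write $h\equiv P(u^2,v^2,K)$. Applying
\eqref{keyeqn} to $[K,h]\in\fk$, we see that $P(A,B,C)-P(A+B,0,C)$ commutes with
$C$. It is therefore a polynomial in $C$. It vanishes when $B=0$, so it is zero.
Thus $h$ is congruent modulo $2$ to a polynomial in $K$ and
$u^2+v^2=K^2+[u,v]$.

Let $\fl$ be the Lie subalgebra of $\ff_\Z\otimes\F_2$ generated by $K$ and
$[u,v]$. We have shown that the reduction of $h$ lies in $U(\fl)$, and so by
PBW it lies in $\fl_n$. The lattice $\fj_n\cap\ff_\Z$ is a direct summand of
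$\ff_\Z$, so its reduction has dimension $\dim\fj_n$. Hence
$\dim\fj_n\leq\dim\fl_n\leq\lambda_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subthm}]
Put $\kappa_n:=\lambda_n-\gamma_n$ for $n\neq2$, and $\kappa_2:=0$. Since
$\lambda_2-\gamma_2=1$,
\[ \prod_{n\geq1}(1-t^n)^{\kappa_n}=\frac{(1-t-t^2)E(t)}{1-t^2}=1-tE(t). \]
We claim that $\dim\fk_n\leq\kappa_n$ for all $n$. In degree $1$, $\fk$ is
spanned by $K$. For $n\geq2$, Lemma \ref{ideallem} gives
$\fk_n\subseteq\fj_n\cap\fI$. This is zero when $n=2$. When $n\geq3$, it has
dimension at most $\lambda_n-\gamma_n$ by Propositions \ref{lowerprop} and
\ref{upperprop}.

Suppose that the inequality is strict for some $n$, and take the least such
$n$. Then $f_\fk=1-tE(t)+dt^n+\cdots$ with $d>0$. By Proposition
\ref{coverprop},
\[ \frac1{f_\fs}=\frac1{1-3t+t^2E(t)}+dt^{n+1}+\cdots, \]
which contradicts Proposition \ref{relprop}. So $f_\fk=1-tE(t)$ and
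$f_\fs=1-3t+t^2E(t)$. The Hilbert series of $U(\fs)$ thus attains the bound in
Proposition \ref{relprop}. It follows that $\ts\to\fs$ is an isomorphism, and
also that the $r_\bn$ generate the ideal $N$ over $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Theorem \ref{subthm} and Proposition \ref{freeprop},
\[ f_\fh=(1-2t)(1-3t)-t(1-3t+t^2E(t))=(1-3t)^2-t^3E(t).\qedhere \]
\end{proof}

\section{Homology and the symmetry group}
\begin{proof}[Proof of Theorem \ref{homthm}]
We know that $\fn$ is free, with $H_1(\fn)$ induced from the trivial
$\fs$-module. By Shapiro's lemma, the only nonzero rows of the Hochschild--Serre
spectral sequence of $\fn\subset\fh$ are $H_*(\fp)$ and $H_*(\fs)\otimes c$.
Both vanish in homological degrees above $2$. So $H_i(\fh)=0$ for $i>3$, and
\begin{equation}\label{hthreeeqn}
H_3(\fh)\cong H_2(\fs)\otimes c.
\end{equation}
The series $f_\fh$ is the alternating sum of the Hilbert series of the
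$H_i(\fh)$. For $i=0,1,2$ these are $1$, $6t$ and $9t^2$. The result now follows
from Theorem \ref{mainthm}.
\end{proof}

The four lines with generators $X,Y,x,y$ are in general position, and the other
three lines are the diagonals of the quadrilateral they form. So $S_4$ acts on
$M$ by projective transformations, and hence on $\fh$, permuting $X,Y,x,y$.

\begin{theorem}
The representation of $S_4$ on $H_3(\fh)$ is a sum of copies of the sign
representation. For $\sigma\in S_4$,
\[ \sum_{k\geq1}\tr(\sigma,\fh_k)\,t^k
=-\sum_{d\geq1}\frac{\mu(d)}{d}\log f_{\sigma^d}(t^d), \]
where $\mu$ is the M\"obius function and $f_\sigma$ is given by the following
table.
\[ \begin{array}{c|c}
\text{cycle type of }\sigma&f_\sigma(t)\\\hline
(1,1,1,1)&1-6t+9t^2-t^3E(t)\\
(2,1,1)&1-2t-t^2+t^3E(t)\\
(2,2)&1-2t+t^2-t^3E(t)\\
(3,1)&1-t^3E(t)\\
(4)&1-t^2+t^3E(t)
\end{array} \]
\end{theorem}
\begin{proof}
The transposition of $Y$ and $x$ fixes $c$ and induces $\tau$ on $\fp$. On
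$\fs=\fe/N$ it is induced by the exchange of $a$ and $b$. This exchange commutes
with every $D_n$, so it sends each $r_\bn$ to $-r_\bn$. Over $\C$, the $r_\bn$
span $H_2(\fs)=N/[\fe,N]$. By \eqref{hthreeeqn}, this transposition acts on
$H_3(\fh)$ as $-1$, and hence so do all its conjugates.

The trace of $\sigma$ on $H_1(\fh)=\fh_1$ is one less than the number of lines
it fixes. This gives the values $6,2,2,0,0$, in the order of the table.
The space $\fh_2$ has a basis with one commutator for each triple point, that
is, for each pair of the four lines, and exchanging the two lines changes the
sign of that commutator. So its traces are $6,0,-2,0,0$. Since
$\Lambda^2\fh_1\cong H_2(\fh)\oplus\fh_2$, the traces on $H_2(\fh)$ are
$9,-1,1,0,-1$.

Thus $f_\sigma$ is the alternating sum of the graded traces of $\sigma$ on the
$H_i(\fh)$, which is the reciprocal of its graded trace on $U(\fh)$. By PBW,
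\[ -\log f_\sigma(t)=\sum_{d,k\geq1}\frac1d\,\tr(\sigma^d,\fh_k)\,t^{dk}, \]
and M\"obius inversion completes the proof.
\end{proof}

\end{document}
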